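\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[a4paper,margin=0.8in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{{\mathcal S}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Uniqueness of solitary water waves of prescribed speed for Froude numbers up to $6/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Steady waves, solitary waves, uniqueness, flow force, Benjamin and Lighthill conjecture}

\begin{document}

\begin{abstract}
We prove that for every Froude number $1<F\le 6/5$ there is exactly one two-dimensional irrotational solitary gravity wave, up to translation. No smallness of the amplitude is assumed, and the wave is not required to lie on a bifurcation branch. The wave is nondegenerate and depends analytically on $F$. Some upper bound on $F$ is necessary by a theorem of Plotnikov, and computations place the loss of uniqueness near $F=1.291$. As a consequence, on an explicit part of the lower boundary of the Benjamin and Lighthill region, the flux, the Bernoulli constant and the flow force determine a single nontrivial steady wave.
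\end{abstract}

\maketitle

\section{Introduction}

A steady wave on water of finite depth has three constants of motion: the flux, the Bernoulli constant $r$ and the flow force $\FF$. Benjamin and Lighthill \cite{BL} made two predictions about them. The first is that, with the flux normalized,
\begin{equation}\label{BL}
\FF_-(r)\le \FF\le \FF_+(r),
\end{equation}
where $\FF_\mp(r)$ belong to the supercritical and the subcritical uniform stream. The second is that the three constants should determine the wave. Inequalities \eqref{BL} were proved by Benjamin \cite{Ben} for Stokes waves and by Lokharu \cite{Lok} for arbitrary unidirectional waves with vorticity. The latter paper also shows that the nontrivial waves with $\FF=\FF_-(r)$ are precisely the solitary waves.

Thus, on the lower boundary of the region \eqref{BL}, the second prediction becomes a classical question: \emph{how many solitary waves travel at a given speed?} Solitary waves of all sizes, up to the extreme one, were constructed by Amick and Toland \cite{AT}. They are symmetric and monotone \cite{CS}, and their Froude numbers satisfy $1<F<1.3451$; see \cite{KLW} and \cite{LW}. Uniqueness is known when $F$ is close to one and the wave is small \cite{GW,Wh}; see \cite{KK} for the Benjamin and Lighthill conjecture in this near-critical regime. These results are perturbative and give no explicit range of $F$. On the other hand, Plotnikov \cite{Pl} proved that for some $F$ there are at least two solitary waves, so no argument can work for all speeds. According to the computations in \cite{LHFe,LHFo}, non-uniqueness is confined to the interval from about $1.291$ to $1.294$. For periodic waves on deep water there are uniqueness results at and near the extreme wave, due to Kobayashi \cite{Ko} and to Li and Yang \cite{LY}; they do not concern a prescribed speed. We know of no earlier uniqueness theorem for solitary waves of prescribed speed outside the perturbative regime.

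In this paper we prove uniqueness for all $1<F\le 6/5$. By the computations just quoted, this is more than two thirds of the interval on which uniqueness is expected, and the waves reach a height of about $0.46$ times the depth. We also prove that these waves are nondegenerate. A condition of this kind is the starting point of perturbation arguments, for instance in \cite{RW}. We do not settle the remaining speeds, nor the second prediction of Benjamin and Lighthill for periodic waves.

Two difficulties have to be overcome. First, the linearized problem does become singular for steep waves, so its kernel cannot be excluded by nodal arguments alone. Second, the speed is not monotone among steep waves, and one must show that none of them is slow. Both are handled mostly on the vertical line below the crest. On this line, an element of the kernel satisfies an energy inequality and two exact moment conditions, one of which is the linearized conservation of the flow force. We show that these are incompatible unless the velocity on the line is very uneven. The velocity is in turn controlled by a comparison with a profile whose square is linear in the depth.

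Several ingredients come from earlier work. The flow force flux function is that of \cite{KLW,Lok}. The relation between the flow force and the variance of the velocity below the crest goes back to Starr \cite{St} and to Keady and Pritchard \cite{KP}. The harmonic function in Lemma \ref{l:davies} is the defect of the approximation of Davies \c{}\cite{Da}. Lokharu and Weber \cite{LW} used a different harmonic function, together with Amick's slope bound \cite{Am}, to estimate the same variance from below; we need to estimate it from above. The energy inequality is of Rellich type, and is related to the monotonicity formula used by Frank and Lenzmann \cite{FL} for fractional equations. All numerical inequalities below are elementary and can be checked by hand.

\section{Statement of the problem}

We consider steady irrotational flows of an ideal fluid over a flat bed, without surface tension. The units are chosen so that gravity and the depth at infinity equal one. The speed of the wave is then the Froude number $F$. In the moving frame the fluid occupies the domain $0<y<1+\eta(x)$, and the stream function satisfies
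\begin{subequations}\label{stream}
\begin{alignat}{2}
\Delta\psi&=0&\qquad&\text{for }0<y<1+\eta,\\
|\nabla\psi|^2+2\eta&=F^2&&\text{on }y=1+\eta,\\
\psi&=F&&\text{on }y=1+\eta,\\
\psi&=0&&\text{on }y=0.
\end{alignat}
\end{subequations}
Fix $\gamma\in(0,1)$. A \emph{solitary wave} is a solution with $\psi$ and $\eta$ bounded in $C^{2,\gamma}$, such that $\inf\psi_y>0$, $\eta\not\equiv0$ and $\eta(x)\to0$ as $|x|\to\infty$.

\subsection{Known properties of solitary waves}
We shall use the following facts.
\begin{itemize}
\item[(A)] Every solitary wave has $F>1$ \cite{KLW}. After a translation, $\eta$ is even, positive and strictly decreasing for $x>0$ \cite{CS}.
\item[(B)] The inclination of the surface is less than $31.15^\circ$, so that $|\eta'|<0.60443$; see \cite{Am} and also \cite{LW}.
\item[(C)] There are $\epsilon,\delta>0$ such that, for each $F\in(1,1+\epsilon)$, exactly one even solitary wave lies within distance $\delta$ of the uniform stream \cite{GW,Wh}. The distance is measured in a fixed H\"older norm, whose choice will not matter.
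\end{itemize}
We always place the crest at $x=0$ and write
\[
H=\eta(0),\qquad h=1+H,\qquad q=\psi_y(0,h).
\]
Thus $q$ is the relative speed at the crest, and $F^2=q^2+2H$.

\subsection{Formulations of main results}
We call a solitary wave \emph{nondegenerate} if the problem, linearized at this wave with $F$ fixed, has no nonzero even solution decaying at infinity. The linearized operator is written out in Section \ref{s:reform}.

\begin{theorem}\label{t:main}
Solitary wave solutions of \eqref{stream} have the following properties:
\begin{itemize}
\item[(i)] if $F\le 6/5$, then $q>5/8$;
\item[(ii)] if $q\ge5/8$, then the wave is nondegenerate;
\item[(iii)] for each $F\in(1,6/5]$ there is exactly one solitary wave, up to translation, and it depends analytically on $F$.
\end{itemize}
\end{theorem}

In the units of \cite{Lok}, where the flux and gravity equal one, a solitary wave has the Bernoulli constant $r=F^{-2/3}(1+F^2/2)$. This is an increasing function of $F>1$, and its value at $F=6/5$ is $r_1=1.5231\ldots$. By \cite[Theorem 2.1(ii)]{Lok}, a steady wave of class $C^{2,\gamma}$ with $\inf\psi_y>0$ and $\FF=\FF_-(r)$ is either the supercritical stream or a solitary wave on this stream. Hence Theorem \ref{t:main} gives

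\begin{corollary}
Let $3/2<r\le r_1$. Up to translation, there are exactly two irrotational steady flows of class $C^{2,\gamma}$ with $\inf\psi_y>0$, unit flux, Bernoulli constant $r$ and flow force $\FF_-(r)$. They are the supercritical stream and one solitary wave.
\end{corollary}

\section{Preliminaries}

\subsection{Reformulation of the problem}\label{s:reform}
The complex potential divided by $F$ maps the fluid domain conformally onto the strip
\[
\Sigma=\{\xi+i\sigma:\ 0<\sigma<1\},
\]
and we take the crest to $\xi=0$. Let $z=x+iy$ be the inverse map and let $\Sigma_+=\Sigma\cap\{\xi>0\}$. From now on $\eta$ denotes the function $y(\xi,1)-1$. The Bernoulli condition reads
\begin{equation}\label{conf}
\mathcal G(y,F):=(F^2-2\eta)|\nabla y|^2-F^2=0\qquad\text{on }\sigma=1.
\end{equation}

Let $X$ be the space of harmonic functions in $C^{2,\gamma}(\overline\Sigma)$ that are even in $\xi$, vanish on $\sigma=0$, and tend to zero as $|\xi|\to\infty$ together with their derivatives up to order two. Let $X'$ be the space of even functions in $C^{1,\gamma}(\R)$ that tend to zero together with their first derivative. Then $\mathcal G$ is an analytic map into $X'$ on the open set
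\[
y-\sigma\in X,\qquad \inf y_\sigma>0,\qquad F>1.
\]
Its zeros with $y\not\equiv\sigma$ are exactly the solitary waves; note that $\re z'=y_\sigma>0$ makes $z$ injective. The derivative of $\mathcal G$ with respect to $y$ is
\begin{equation}\label{lin}
LY=2(F^2-2\eta)\nabla y\cdot\nabla Y-2|\nabla y|^2\,Y\qquad\text{on }\sigma=1,
\end{equation}
and nondegeneracy means that $L:X\to X'$ is injective.

At a solitary wave, $L$ is a Fredholm operator of index zero. Indeed, the boundary condition is uniformly oblique. Its limit at infinity, $2(F^2Y_\sigma-Y)$, has the symbol $2(F^2k\coth k-1)\ge2(F^2-1)>0$, and a linear homotopy of the coefficients joins $L$ to this invertible operator. See \cite{Wh,HW} for this standard argument.

We write the complex velocity as
\[
U=\psi_y+i\psi_x=F/z'=e^{\tau+i\theta},
\]
so that $\tau_\xi=\theta_\sigma$ and $\tau_\sigma=-\theta_\xi$. The angle $\theta$ vanishes on $\sigma=0$ and on $\xi=0$, and $U\to F$ as $|\xi|\to\infty$. On the top of the strip we have
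\begin{equation}\label{top}
e^{2\tau}=F^2-2\eta,\qquad \eta_\xi=-Fe^{-\tau}\sin\theta,\qquad \tau_\xi=Fe^{-3\tau}\sin\theta .
\end{equation}
On the crest line $\xi=0$ the velocity is real. We denote it by $u$, so that $u\,dy=F\,d\sigma$ there.

\subsection{General bounds for solutions}
By (A), (B) and the maximum principle,
\begin{equation}\label{bounds}
\theta\ge0\ \text{ in }\Sigma_+,\qquad 3|\sin\theta|\le1.552\ \text{ and }\ q\le e^\tau\le F\ \text{ in }\Sigma .
\end{equation}
The last equation in \eqref{top} now bounds $\tau_\xi$ on the top, so $\tau$ and $\theta$ are bounded in $C^\gamma(\overline\Sigma)$. Repeating this argument, we bound them in every $C^k(\overline\Sigma)$, with constants depending only on $k$, an upper bound for $F$ and a lower bound for $q$.

\begin{lemma}\label{l:W}
The function $W(\xi)=e^{-3\tau(\xi,1)}/\cos\theta(\xi,1)$ is nonincreasing for $\xi\ge0$.
\end{lemma}
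\begin{proof}
The pressure $P=1+\frac12F^2-y-\frac12|U|^2$ is superharmonic, vanishes on the top and tends to $1-\sigma$ at infinity. On the bed $P_\sigma=-y_\sigma<0$, so no minimum is attained there. Hence $P\ge0$, and on the top
\[
0\ge P_\sigma=-Fe^{-\tau}\cos\theta+e^{2\tau}\theta_\xi .
\]
By \eqref{top}, it follows that $(1/W)_\xi=(3F\cos\theta-e^{3\tau}\theta_\xi)\sin\theta\ge0$ for $\xi\ge0$.
\end{proof}

\subsection{The flow force flux function}
The holomorphic function $(U-F)^2z'$ is real on the bed. Therefore
\[
\Phi(\xi,\sigma)=\int_0^\sigma\re\big((U-F)^2z'\big)(\xi,\sigma')\,d\sigma'
\]
is harmonic, vanishes on the bed and tends to zero at infinity. Since $Uz'=F$, relations \eqref{top} show that on the top
\[
\Phi_\xi=\im\big(FU-2F^2+F^2z'\big)=-e^{2\tau}\eta_\xi+F^2\eta_\xi=2\eta\eta_\xi .
\]
Thus
\begin{equation}\label{flux}
\Phi=\eta^2\qquad\text{on }\sigma=1 .
\end{equation}
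We draw two consequences from this. Let $\av{\cdot}$ denote the average over the top with respect to the probability measure
\[
d\mu=\frac{\pi}{4}\,\frac{d\xi}{\cosh^2(\pi\xi/2)},\qquad \mu([-a,a])=\tanh\frac{\pi a}{2}.
\]

\begin{lemma}\label{l:moments}
Put $D=1+H-F^2=1-q^2-H$ and $m=\av\eta$. Then
\begin{gather}
\int_0^hu\,dy=F,\qquad h\int_0^hu^2\,dy-F^2=H^2D>0,\label{mom}\\
\av{(\eta-m)^2}=\frac{m^2(F^2-1-m)}{1+m}.\label{bed}
\end{gather}
\end{lemma}
\begin{proof}
The first integral in \eqref{mom} is the flux. At $\xi=0$, relation \eqref{flux} reads $\int_0^h(u-F)^2dy=H^2$, which gives the second identity. Positivity follows from the Cauchy--Schwarz inequality, because $u$ is not constant.

If $g$ is bounded and harmonic in $\Sigma$ and vanishes on the bed, then $g_\sigma(0,0)=\av g$ by the Poisson formula. Let $u_b=U(0,0)$. Taking $g=y-\sigma$ and $g=\Phi$, we get
\[
F/u_b=1+m,\qquad (u_b-F)^2F/u_b=\av{\eta^2}.
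\]
Hence $\av{\eta^2}=F^2m^2/(1+m)$, which is \eqref{bed}.
\end{proof}

Note that $D>0$ is equivalent to $F^2+q^2<2$ and to $h<2-q^2$. In particular, $q<1$.

\subsection{The velocity below the crest}
We regard $u$ as a function of the depth $s=h-y\in[0,h]$ below the crest and put $j=uu_s$.

\begin{lemma}\label{l:davies}
The function $u$ is nondecreasing in $s$, and $(j-\frac13)/u^3$ is nonincreasing in $s$.
\end{lemma}
\begin{proof}
On the crest line $\partial_s=-(u/F)\partial_\sigma$ and $u_\sigma=-u\theta_\xi$. Hence $j=u^3\theta_\xi/F$, which is nonnegative by \eqref{bounds}. Consider the harmonic function
\[
E=\theta_\sigma+\tfrac13F\im U^{-3}=\theta_\sigma-\tfrac13Fe^{-3\tau}\sin3\theta
\]
in $\Sigma_+$. It vanishes on $\xi=0$ and at infinity. On the bed $E=\theta_\sigma\ge0$, and on the top $E=\frac43Fe^{-3\tau}\sin^3\theta\ge0$ by \eqref{top}. Therefore $E\ge0$ in $\Sigma_+$, and on the crest line
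\[
0\le E_\xi=\theta_{\xi\sigma}-Fu^{-3}\theta_\xi=\partial_\sigma\Big(\theta_\xi-\frac{F}{3u^3}\Big)=F\,\partial_\sigma\frac{j-\frac13}{u^3}.\qedhere
\]
\end{proof}

The mean velocity $\bar u=F/h$ is larger than $q$. Hence there is a unique $w>q$ for which the profile
\[
\tilde u(s)=\sqrt{q^2+(w^2-q^2)s/h}
\]
has the same mean $\bar u$. The values of $\tilde u$ are distributed on $[q,w]$ with the density $2t/(w^2-q^2)$. A direct integration gives
\begin{equation}\label{tilde}
\bar u-q=\frac{(w-q)(2w+q)}{3(w+q)},\qquad
\frac1h\int_0^h(\tilde u-\bar u)^2ds=\chi\,(\bar u-q)^2,\qquad
\chi=\frac12-\frac{3}{2(2+q/w)^2}\le\frac13 .
\end{equation}
In particular,
\begin{equation}\label{wu}
\tfrac12(3\bar u-q)\le w\le2\bar u-q .
\end{equation}

For fixed $q$, the function $\bar u=2F/(2+F^2-q^2)$ increases on the admissible interval $1<F<\sqrt{2-q^2}$. Thus
\begin{equation}\label{ubar}
\frac{2}{3-q^2}\le\bar u\le\frac1{\sqrt{2-q^2}} .
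\end{equation}
It follows that
\begin{equation}\label{wlow}
w\ge\frac3{3-q^2}-\frac q2>\frac56 .
\end{equation}
The last inequality is equivalent to $3q^3+5q^2-9q+3>0$. This holds because the polynomial has the value $0.048$ and the slope $0.24$ at $q=0.6$, and its second derivative is at least $10$.

Finally, $(2-q^2)^{-1/2}-q$ is convex and vanishes at $q=1$. Evaluating it at $q=0.45$ and at $q=5/8$, we obtain from \eqref{ubar} and \eqref{wu} that
\begin{equation}\label{wup}
\bar u-q\le0.54(1-q)\ \text{ if }q\ge0.45,\qquad\quad w\le1\ \text{ if }q\ge5/8 .
\end{equation}

\begin{lemma}\label{l:comp}
Let $q\ge0.45$. Then for every smooth convex function $\Psi$ on $(0,\infty)$,
\begin{equation}\label{convex}
\int_0^h\Psi(u)\,ds\le\int_0^h\Psi(\tilde u)\,ds .
\end{equation}
In particular,
\begin{equation}\label{var}
\frac{H^2D}{(F-qh)^2}=\frac{D\,(F+qh)^2}{\big(2-q^2(2+H)\big)^2}\le\chi .
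\end{equation}
\end{lemma}
\begin{proof}
We first show that the constant $\tilde\jmath=\tilde u\tilde u_s=(w^2-q^2)/(2h)$ is less than $1/3$. By \eqref{wu} we have $\tilde\jmath\le2F(\bar u-q)/h^2$. For fixed $q$ the ratio $F/h^2$ decreases in $F$, since $h<2<2F^2$, and so it is at most $4/(3-q^2)^2$. By \eqref{wup},
\[
\tilde\jmath\le\frac{4.32\,(1-q)}{(3-q^2)^2}.
\]
The right-hand side decreases in $q$ and is less than $0.31$ at $q=0.45$.

Suppose that $j(s_0)\le\tilde\jmath$ for some $s_0$. Then $\lambda=(j-\frac13)/u^3$ is negative at $s_0$, and for $s\ge s_0$ Lemma \ref{l:davies} gives
\[
j(s)=\tfrac13+\lambda(s)u(s)^3\le\tfrac13+\lambda(s_0)u(s_0)^3=j(s_0)\le\tilde\jmath .
\]
Therefore $u^2-\tilde u^2$, which vanishes at $s=0$, first increases and then does not increase. Since $u$ and $\tilde u$ have equal means, there is $s_1$ such that $u\ge\tilde u$ on $[0,s_1]$ and $u\le\tilde u$ on $[s_1,h]$. As $\Psi'(u)$ is nondecreasing in $s$,
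\[
\Psi(\tilde u)-\Psi(u)\ge\Psi'(u)(\tilde u-u)\ge\Psi'(u(s_1))(\tilde u-u).
\]
Integration gives \eqref{convex}. For \eqref{var} we take $\Psi(t)=(t-\bar u)^2$ and use \eqref{mom}, \eqref{tilde} and the identity $F^2-q^2h^2=H(2-q^2(2+H))$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

\subsection{Proof of part (i) of Theorem \ref{t:main}}
Let $F\le6/5$. We exclude in turn the ranges $q\le0.45$ and $0.45\le q\le5/8$.

\begin{lemma}\label{l:steep}
If $F\le6/5$, then $q>0.45$.
\end{lemma}
\begin{proof}
Assume that $q\le0.45$. We shall show that the variance of $\eta$ is too large for \eqref{bed}. On the top put
\[
\hat\eta=0.72-\tfrac12e^{2\tau}=\eta+\tfrac12(1.44-F^2),\qquad \hat m=\av{\hat\eta},\qquad V=\av{(\hat\eta-\hat m)^2}.
\]
Then $0<m\le\hat m$ and $F^2-1-m\le0.44-\hat m$. Since $V>0$, relation \eqref{bed} gives
\begin{equation}\label{Vup}
0<\hat m<0.44,\qquad V\le\frac{\hat m^2(0.44-\hat m)}{1+\hat m}.
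\end{equation}

By \eqref{top} and \eqref{bounds},
\[
e^{3\tau(\xi,1)}\le q^3+1.552F|\xi|\le0.0912+1.8624|\xi| .
\]
Let $0.32\le t\le0.6$. The inequality $\hat\eta\ge t$ is equivalent to $e^{3\tau}\le(1.44-2t)^{3/2}$. The last function is convex, and its tangent at $t=0.5$ shows that
\[
(1.44-2t)^{3/2}\ge0.0928+1.9899\,(0.6-t).
\]
Hence $\hat\eta\ge t$ whenever $|\xi|\le1.068\,(0.6-t)$, and
\[
\mu\{\hat\eta\ge t\}\ge\tanh\big(1.677\,(0.6-t)\big)\ge1.56\,(0.6-t).
\]
In the last step we used the concavity of $\tanh$ and $\tanh(1.677\cdot0.28)>0.437$. Integrating in $t$, we find for $0.32\le a\le0.6$ that
\begin{equation}\label{tails}
\av{(\hat\eta-a)_+}\ge0.78\,(0.6-a)^2,\qquad \av{(\hat\eta-a)_+^2}\ge0.52\,(0.6-a)^3 .
\end{equation}

Suppose first that $\hat m<0.32$. Then $V\ge\av{(\hat\eta-0.32)_+^2}>0.0114$. On the other hand, the upper bound in \eqref{Vup} is at most $0.0096$ for $\hat m\le0.2$, and at most $\frac4{27}(0.44)^3/1.2<0.0106$ for $\hat m\ge0.2$. This is a contradiction.

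Now let $\hat m=0.44-p$ with $0<p\le0.12$. The positive and negative parts of $\hat\eta-\hat m$ have equal averages. By Jensen's inequality and \eqref{tails},
\begin{align*}
V&\ge\av{(\hat\eta-\hat m)_+^2}+\av{(\hat\eta-\hat m)_+}^2\ge0.52\,(0.16+p)^3+0.6\,(0.16+p)^4\\
&\ge0.00252+0.0497p+0.34p^2 .
\end{align*}
The convex function $\hat m^2/(1+\hat m)$ does not exceed $0.1345-0.47p$ at $p=0$ and at $p=0.12$, and hence on the whole interval. Thus \eqref{Vup} implies
\[
0.81p^2-0.0848p+0.00252\le0 .
\]
This is impossible, because the discriminant is negative.
\end{proof}

Assume now that $0.45\le q\le5/8$. By \eqref{wlow} we have $q/w\le3/4$, so that $\chi<0.302<(0.55)^2$. We show that the left-hand side of \eqref{var} exceeds $(0.55)^2$.

Fix $q$ and regard this expression as a function of $H$, on the interval where $1<F\le6/5$. There $0<D<\frac12(1-q^2)$ and $q^2h<q^2(2-q^2)<1$. The logarithmic derivative with respect to $H$ is therefore
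\[
-\frac1D+\frac{2(F^{-1}+q)}{F+qh}+\frac{2q^2}{2-q^2(2+H)}
<-\frac2{1-q^2}+2+\frac{2q^2}{1-q^2}=0 .
\]
So it is enough to consider $F=6/5$, when $H=0.72-q^2/2$ and $D=0.28-q^2/2$. We have to check that
\[
g(q)=H\sqrt D-0.55\,(1.2-qh)>0\qquad\text{for }0.45\le q\le0.625 .
\]
The term $qh=1.72q-q^3/2$ is concave. The term $H\sqrt D$ is concave as well. Indeed,
\[
-\frac{d}{dq}\big(H\sqrt D\big)=\frac{q\,(1.28-1.5q^2)}{2\sqrt D},
\]
and the logarithmic derivative of this positive function is
\[
\frac1q+\frac q{0.56-q^2}-\frac{3q}{1.28-1.5q^2}\ge1.6+1.25-2.71>0 .
\]
Thus $g$ is concave. Since
\[
g(0.45)>0.2615-0.2594>0,\qquad g(0.625)>0.152-0.136>0,
\]
it is positive on the whole interval. This contradicts \eqref{var} and proves (i).

\subsection{Proof of part (ii) of Theorem \ref{t:main}}
Let $Y\in X$ satisfy $LY=0$, and put $Y_0=Y(0,1)$. Define real functions $G$ and $\Gamma$ by
\[
G+i\Gamma=\frac{Y_\sigma+iY_\xi}{z'} .
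\]
This function is holomorphic, is real on the bed and on the crest line, and tends to zero at infinity. The next lemma holds for every solitary wave.

\begin{lemma}\label{l:kernel}
On the crest line,
\begin{equation}\label{three}
\int_0^hG\,dy=Y_0,\qquad\int_0^hu^2G\,dy=q^2Y_0,\qquad\int_0^huG^2\,dy\le\frac{Y_0^2}{q}.
\end{equation}
\end{lemma}
\begin{proof}
On the crest line $G\,dy=Y_\sigma\,d\sigma$, which gives the first relation.

Since $G=\nabla y\cdot\nabla Y/|\nabla y|^2$, the equation $LY=0$ says that $Y=e^{2\tau}G$ on the top. There we put $A=e^\tau Y=e^{3\tau}G$, so that $A(0)=qY_0$. From
\[
Y_\xi=\im\big((G+i\Gamma)z'\big)=Fe^{-\tau}(\Gamma\cos\theta-G\sin\theta)
\]
and \eqref{top} we obtain
\begin{equation}\label{A}
A_\xi=F\,\Gamma\cos\theta .
\end{equation}

Let $f$ be holomorphic in $\Sigma_+$, continuous up to the boundary, real on the bed and on the crest line, and let it tend to zero at infinity. Cauchy's theorem on long rectangles gives
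\begin{equation}\label{cauchy}
\int_0^1f(0,\sigma)\,d\sigma=-\int_0^\infty\im f(\xi,1)\,d\xi .
\end{equation}
First take $f=FU(G+i\Gamma)$. On the top, \eqref{top} and \eqref{A} give
\[
\im f=Fe^\tau(G\sin\theta+\Gamma\cos\theta)=(e^\tau A)_\xi .
\]
Since $F\,d\sigma=u\,dy$, the identity \eqref{cauchy} is the second relation in \eqref{three}.

Next take $f=F(G+i\Gamma)^2$. On the top $\im f=2FG\Gamma=W(A^2)_\xi$, with $W$ as in Lemma \ref{l:W}. Integrating by parts and using that lemma, we get
\[
\int_0^huG^2\,dy=W(0)A(0)^2+\int_0^\infty W_\xi A^2\,d\xi\le\frac{Y_0^2}{q}.\qedhere
\]
\end{proof}

If $Y_0=0$, then $G=0$ on the crest line by \eqref{three}. In this case $G+i\Gamma\equiv0$ by analyticity, and so $Y\equiv0$. It remains to show that $Y_0\ne0$ is impossible when $q\ge5/8$.

For any $\kappa\in\R$, the first two relations in \eqref{three} give
\[
\kappa Y_0=\int_0^h(\kappa+q^2-u^2)\,G\,dy .
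\]
If $Y_0\ne0$, the Cauchy--Schwarz inequality and the third relation imply
\[
q\kappa^2\le\int_0^h\Psi(u)\,ds,\qquad\Psi(t)=\frac{(\kappa+q^2-t^2)^2}{t}.
\]
The function $\Psi(t)=(\kappa+q^2)^2/t-2(\kappa+q^2)t+t^3$ is convex. By Lemma \ref{l:comp} we may replace $u$ by $\tilde u$, which gives
\[
q\kappa^2\le\frac{2h}{w^2-q^2}\int_q^w(\kappa+q^2-t^2)^2dt=\frac{2h}{w+q}\,(\kappa^2-2\kappa p_1+p_2),
\]
where
\[
p_1=\tfrac13(w-q)(w+2q),\qquad p_2=\tfrac1{15}(w-q)^2(3w^2+9wq+8q^2).
\]
Choosing $\kappa=p_2/p_1$, we arrive at
\begin{equation}\label{final}
\frac{q(w+q)}{2h}\le1-\frac{p_1^2}{p_2}=R\Big(\frac qw\Big),\qquad R(t)=\frac{4+7t+4t^2}{9+27t+24t^2}.
\end{equation}
The function $R$ decreases for $t\ge0$, since the numerator of $R'$ is $-45-120t-60t^2$. By \eqref{wup} we have $q/w\ge5/8$, and hence
\[
R(q/w)\le R(5/8)=\tfrac{53}{188}<0.282 .
\]
On the other hand, \eqref{wlow} and $h<2-q^2$ give
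\[
\frac{q(w+q)}{2h}\ge\frac{q\,(q+5/6)}{2(2-q^2)}\ge\frac{175}{618}>0.283 .
\]
This contradicts \eqref{final} and proves (ii).

\subsection{Proof of part (iii) of Theorem \ref{t:main}}
Let $\mathcal M$ be the set of pairs $(y-\sigma,F)\in X\times(1,6/5]$ that correspond to solitary waves. By part (i) and \eqref{bounds}, on $\mathcal M$ the function $y_\sigma=Fe^{-\tau}\cos\theta$ is bounded away from zero. Moreover, $y$ is bounded in every $C^k(\overline\Sigma)$, uniformly on $\mathcal M$.

\begin{lemma}\label{l:compact}
For each $F_0\in(1,6/5]$ the set $\mathcal M\cap\{F\ge F_0\}$ is compact. Furthermore, $H\to0$ as $F\to1$ on $\mathcal M$.
\end{lemma}
\begin{proof}
We claim that $\eta\to0$ as $|\xi|\to\infty$, uniformly on $\mathcal M$. Otherwise, by monotonicity, there are waves in $\mathcal M$ with $\eta_n\ge d_0>0$ on $[0,2\xi_n]$, where $\xi_n\to\infty$. Shift them by $\xi_n$ and pass to a locally convergent subsequence. The limit is a solution of \eqref{conf} on the whole strip, with a nonincreasing profile $\eta\ge d_0$, and it satisfies \eqref{flux}. Letting $\xi\to+\infty$, we obtain a uniform stream $y=(1+d)\sigma$ with $d\ge d_0$. For this stream, \eqref{conf} and \eqref{flux} read
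\[
(F^2-2d)(1+d)^2=F^2,\qquad \frac{F^2d^2}{1+d}=d^2 .
\]
The second equation gives $F^2=1+d$, and then the first gives $d=0$. This contradiction proves the claim.

Together with the uniform $C^k$ bounds, the claim shows that $\mathcal M$ is relatively compact in $X\times[1,6/5]$. A limit of waves with $F\ge F_0$ is nontrivial, because $H>F^2-1$ by \eqref{mom}. This proves the first statement.

Suppose now that $F\to1$ and $H\to H_0>0$ along a sequence in $\mathcal M$. In the limit $q^2=1-2H_0$ and $D=H_0$, and $q\ge5/8$ gives $H_0<0.305$. Passing to the limit in \eqref{var} and using $\chi\le1/3$, we get
\[
3(1+qh)^2\le H_0(3+2H_0)^2<4 .
\]
This is false, since $qh\ge5/8$.
\end{proof}

By parts (i) and (ii), the operator $L$ is injective at each point of $\mathcal M$. It has index zero, so it is invertible. The analytic implicit function theorem shows that near each of its points $\mathcal M$ is an analytic graph over $F$. By Lemma \ref{l:compact}, the number $n(F)$ of solitary waves with Froude number $F$ is therefore finite and locally constant on $(1,6/5]$. Hence it is constant.

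As $F\to1$, we have $H\to0$ by Lemma \ref{l:compact}. By interpolation with the uniform $C^k$ bounds, all waves in $\mathcal M$ then converge to the uniform stream in every H\"older norm. Thus (C) gives $n(F)=1$ for $F$ close to one. Consequently $n(F)=1$ for all $F\in(1,6/5]$, and the wave depends analytically on $F$. This completes the proof of Theorem \ref{t:main}.

\end{document}
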